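\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}

\title{Stable blowup with log correction for Schr\"odinger equations without gauge invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the log-corrected Type-I blowup of the semilinear heat equation survives if diffusion is replaced by dispersion. Let $F$ be a homogeneous polynomial in $u,\bar u$ such that the ODE $u_t=F(u)$ has an attracting blowup ray. Apart from a degenerate case, $u_t=i\Delta u+F(u)$ admits such a blowup exactly when a computable constant is positive. The blowup is then stable, in every dimension and without symmetry, in every $H^s$ with $s\ge0$ above the scaling exponent. For the Hamiltonian nonlinearities $\bar u^p$ the core has width $(T-t)^{1/2}|\log(T-t)|^{1/4}$, and all large multiples of a generic datum blow up in this way at a single point. In one dimension, every power $|\log(T-t)|^{1/(2\nu)}$, $\nu=1,2,\dots$, is the stable law for some $F$. In the mass-subcritical range, data with global solutions are nowhere dense in $L^2$.
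\end{abstract}

\section{Introduction}
This paper concerns the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
u_t=i\Delta u+F(u),\qquad F(u)=\sum_{j+k=p}f_{jk}u^j\bar u^k,
\end{equation}
where $u(t):\Rb^n\to\mathbb C$, $p\ge2$ and $f_{jk}\in\mathbb C$. Put
$$a=\frac1{p-1},\qquad s_c=\frac n2-2a .$$
The scaling of \eqref{nls} preserves the $\dot H^{s_c}$ norm. We call $s$ \emph{admissible} if $s\ge0$ and $s>s_c$. For such $s$ the equation is locally well posed in $H^s$ \cite{CW,Caz}.

For the heat equation $u_t=\Delta u+u^2$, the stable singularity is
$$u\approx\Big(T-t+\frac{|x|^2}{8|\log(T-t)|}\Big)^{-1};$$
see \cite{BKo,BKu,MZ}, and \cite{HV} for its genericity in one dimension. The ODE drives the blowup, and diffusion contributes only the logarithm. Hou, Nguyen and Wang \cite{HNW} reproved its stability by dynamic rescaling and weighted energy estimates. They expected the approach to extend to other Type-I singularities with non-self-adjoint linearization, and their computations suggested that the profile also attracts large perturbations. We take up both questions for \eqref{nls}, which has no dissipation, no parabolic smoothing and no comparison principle.

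Write $e^{-i\phi}F(e^{i\phi})=g(\phi)+ih(\phi)$ with $g,h$ real. For $u=Re^{i\phi}$ the ODE $u_t=F(u)$ reads $R_t=R^pg(\phi)$, $\phi_t=R^{p-1}h(\phi)$. We assume throughout that it has an \emph{attracting blowup ray}, that is, a zero of $h$ at which $h'<0<g$. After multiplying $u$ by a complex constant,
\begin{equation}\label{ray}
g(0)=1,\qquad h(0)=0,\qquad h'(0)=-m<0 .
\end{equation}
Let $A=\frac{4p}{(p-1)(p-1+m)}$, and define an order $\nu$ and a constant $\kappa$ by
\begin{equation}\label{kappa}
\begin{aligned}
&\nu=1,\quad\kappa=Ag'(0)&&\text{if }g'(0)\ne0,\\
&\nu=2,\quad\kappa=2A\Big[4p+n\Big(p-1-\frac{g''(0)}m\Big)\Big]&&\text{if }g'(0)=0 .
\end{aligned}
\end{equation}
If $n=1$, these two constants begin a sequence $\kappa_1,\kappa_2,\dots$ constructed in Section~\ref{sec:app}. When both vanish, we let $\kappa=\kappa_\nu$ be its first nonzero term, if there is one. For $\kappa>0$ set
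$$b=(\nu\kappa)^{-1/\nu},\qquad \ell(t)=(T-t)^{\frac12}|\log(T-t)|^{\frac1{2\nu}} .$$

\begin{theorem}\label{thm1}
Let $\kappa>0$ and let $s$ be admissible. There is a nonempty open set $\Oc_s\subset H^s(\Rb^n)$ such that every solution with data in $\Oc_s$ blows up in $H^s$ at a finite time $T$, and for some $x_*\in\Rb^n$,
\begin{equation}\label{profile}
\lim_{t\to T}(T-t)^au\big(x_*+\ell(t)z,t\big)=\Big(\frac a{1+b|z|^2}\Big)^a\quad\text{in }L^\infty+H^s .
\end{equation}
Both $T$ and $x_*$ are continuous on $\Oc_s$. If $s\ge n+24$ and the datum is Schwartz, then $u(t)$ converges uniformly outside every neighborhood of $x_*$, and
\begin{equation}\label{final}
u(x,T)\sim\Big(\frac{a\,\big(2\big|\log|x-x_*|\big|\big)^{1/\nu}}{b\,|x-x_*|^2}\Big)^a\quad\text{as }x\to x_* .
\end{equation}
\end{theorem}

The sign condition is necessary, whatever the form of the correction.

\begin{theorem}\label{thm2}
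Let $\kappa\ne0$, and let $K$ be a large integer depending on $n$ and $F$. Then $\kappa>0$ if and only if there are a solution $u\in C([0,T);H^K)$, points $x(t)$, lengths $l(t)$ with $(T-t)/l(t)^2\to0$, and a positive definite matrix $B$, such that
$$\lim_{t\to T}(T-t)^au\big(x(t)+l(t)z,t\big)=\Big(\frac a{1+z\cdot Bz}\Big)^a\quad\text{in }L^\infty\cap\dot H^K .$$
\end{theorem}

The set $\Oc_s$ reaches far beyond small perturbations of the profile.

\begin{theorem}\label{thm3}
\textup{(i)} Let $F=u^j\bar u^k$ with $k\ge j$, so that $m=k-j+1$. For $\varphi$ in an open dense subset of the Schwartz space, there is an $m$-th root of unity $\omega$ such that, for each admissible $s$, we have $M\omega\varphi\in\Oc_s$ for all large $M>0$. Multiplication by $\omega$ is a symmetry of \eqref{nls}.

\textup{(ii)} Let $F$ be any nonlinearity with $\kappa>0$ and $p<1+4/n$. Then the data whose solutions exist for all $t\ge0$ form a nowhere dense subset of $L^2$.
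\end{theorem}

\begin{remark}\label{rem:ex}
For $F=u^j\bar u^k$ with $k\ge j$ we have $g=\cos m\phi$ and $h=-\sin m\phi$. Hence
$$\nu=2,\qquad\kappa=\frac{8p}{p-1}\Big(n+\frac{2p}k\Big)>0 .$$
This covers $|u|^2$ and $\bar u^p$, with any nonzero complex coefficient. The latter equation conserves $\int|\nabla u|^2+\frac2{p+1}\operatorname{Im}u^{p+1}$, and its blowup is stable in the energy space whenever $s_c<1$. For $n=1$, each $\nu\in\{1,\dots,p\}$ occurs with $\kappa>0$ for some $F$ of degree $p$; see Section~\ref{sec:app}.
\end{remark}

\begin{remark}\label{rem:sharp}
The condition $s>s_c$ is sharp up to the endpoint. If $0\le s<s_c$, every Schwartz datum has arbitrarily small $H^s$ perturbations that blow up arbitrarily soon; see Section~\ref{sec:dense}. We do not treat $s=s_c$, the degenerate case $\kappa=0$, or nonlinearities without an attracting ray, such as $u^p$. Theorem~\ref{thm3} does not assert that \eqref{profile} is generic among all blowup solutions.
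\end{remark}

\subsection{Literature review and main contributions}
For $F=|u|^p$, blowup has been proved by test function arguments \cite{IW,Oh,II}, which do not describe the singularity. The closest constructions are those of Cazenave, Martel and Zhao \cite{CMZ} and Cazenave, Han and Martel \cite{CHM}, for gauge-invariant source terms. They solve backward from very flat profiles, for which dispersion is smaller by a power of $T-t$, and they do not obtain stability. Stability of ODE blowup is known for wave equations, where the speed of propagation is finite and no logarithm appears; see \cite{KL} and its references. Rough perturbations of the log-log blowup for the mass-critical Schr\"odinger equation are treated in \cite{CR,MMSZ}.

On the dissipative side, log-corrected blowup for the complex Ginzburg--Landau equation was obtained in \cite{MaZ,CHNW}. The exponent $1/4$ appears there on a critical curve of parameters \cite{NZ}.

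Several ideas below are borrowed. We follow \cite{HNW} in fixing the parameters by vanishing conditions at the center and treating the Laplacian as a perturbation. The amplitude--phase variables and the modulation of the full Hessian come from \cite{CHNW}. Rescaling in discrete steps goes back to \cite{BKo}, and the renormalization viewpoint to \cite{BKu}. The damping of a high Sobolev norm by scaling is used in \cite{MRRS,HNW}. For rough data we combine Bourgain's high--low decomposition \cite{Bou} with local smoothing \cite{KPV}.

Our main tool is a contraction estimate for one rescaling step, Proposition~\ref{prop}, which uses neither dissipation nor a conservation law. It reduces \eqref{nls} to a gradient descent for one positive definite matrix, and this gives the criterion, the logarithmic law and the isotropy of the limit. It holds at low regularity because high frequencies leave the core before the ODE can amplify them.

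\subsection{Notations}
$D$ is the closed unit ball, and $\langle z\rangle=(1+|z|^2)^{1/2}$. The letter $B$ always denotes a symmetric positive definite matrix. We assume $\kappa\neq0$, fix an admissible $s$, and fix integers
$$K\ge s+n+2\nu+2\Lambda+6,\qquad P=2K+\nu+2,$$
where $\Lambda=a|F'(1)|$ and $F'$ is the real derivative of $F$. Let $\|f\|_X=\|f\|_\infty+\|\nabla^Kf\|_2$. By the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\|\nabla^df\|_{2K/d}\lesssim\|f\|_\infty^{1-d/K}\|\nabla^Kf\|_2^{d/K},
\end{equation}
$X$ is an algebra. Its norm also controls $\|\nabla^df\|_\infty$ for $d<K-n/2$.

\section{Dynamic rescaling formulation and normalization conditions}
We work with the family of equations
\begin{equation}\label{lam}
w_t=i\lambda\Delta w+F(w).
\end{equation}
If $w$ solves \eqref{lam}, then $\tau^aw(z_*+\zeta z,t_1+\tau t)$ solves it with parameter $\lambda\tau/\zeta^2$. For $\lambda=0$ there are the exact solutions
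$$Q_B(z,t)=(a/y)^a,\qquad y=1-t+z\cdot Bz .$$
We write $Q_B$ for $Q_B(\cdot,0)$.

\subsection{The approximate profile}\label{sec:app}
Where $w\ne0$, put $w=(a/v)^ae^{i\phi}$ with $v>0$. Then \eqref{lam} becomes
\begin{equation}\label{polar}
\begin{aligned}
v_t&=-g(\phi)+\lambda\Big(\frac va\Delta\phi-2\nabla v\cdot\nabla\phi\Big),\\
\phi_t&=\frac avh(\phi)+\lambda\Big(a(a+1)\frac{|\nabla v|^2}{v^2}-a\frac{\Delta v}v-|\nabla\phi|^2\Big).
\end{aligned}
\end{equation}
Let $Z=|Bz|^2/y$, $c_1=2A(p-1-g''(0)/m)$ and $c_2=8pA$. Define
$$\Pc(B)=c_1(\tr B)B^2+c_2B^3\ \text{ if }\nu=2,\qquad\Pc(B)=\kappa B^{\nu+1}\ \text{ otherwise}.$$
Note that $\kappa=nc_1+c_2$ when $\nu=2$.

\begin{lemma}\label{lem:app}
There are polynomials $\phi_d,v_d$ in $Z$ and the entries of $B$ such that
$$\phi^*=\sum_{d=1}^\nu\lambda^d\phi_d,\qquad v^*=y+y\sum_{d=1}^\nu\lambda^dv_d+\lambda^\nu\,(z\cdot\Pc(B)z)\log y$$
solve \eqref{polar} up to $O(\lambda^{\nu+1})$. The bound holds with all derivatives, locally uniformly in $z$, $B$ and $t<1$.
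\end{lemma}

\begin{proof}
We expand in $\lambda$, using
\begin{equation}\label{Zid}
(y\partial_t+am)Z^d=(d+am)Z^d,\qquad\partial_t(yZ^d)=(d-1)Z^d .
\end{equation}
Thus the phase equation can be solved for any polynomial source. The same holds for the amplitude equation, except for terms of the form $-z\cdot\Pc z/y$. Such a term is the time derivative of $(z\cdot\Pc z)\log y$.

At first order, $(y\partial_t+am)\phi_1=-2a\tr B+4a(a+1)Z$. Therefore
$$\phi_1=-\frac2m\tr B+AZ .$$
The source in the amplitude equation is $-g'(0)\phi_1$, whose exceptional part is $-Ag'(0)Z$. This settles $\nu=1$.

If $g'(0)=0$, take $v_1=0$ and solve $(y\partial_t+am)\phi_2=\frac a2h''(0)\phi_1^2$. The second order source for $v$ is
$$-\tfrac12g''(0)\phi_1^2+A\Big(\frac ya\Delta Z-2\nabla y\cdot\nabla Z\Big).$$
Direct differentiation gives
$$\frac ya\Delta Z-2\nabla y\cdot\nabla Z=2(p-1)\big(\tr B^2-(\tr B)Z\big)-8p\frac{z\cdot B^3z}y+8pZ^2 .$$
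The exceptional part of the source is therefore $-z\cdot\big(c_1(\tr B)B^2+c_2B^3\big)z/y$. This settles $\nu=2$.

For $n=1$ we have $y_z^2/y=4Z$, $y_{zz}=2B$ and $Z_z=2Bz(B-Z)/y$. So $y_zZ_z$, $yZ_z^2$ and $yZ_{zz}$ are homogeneous polynomials in $(B,Z)$. Until a logarithm appears, the sources at order $d$ are therefore homogeneous polynomials of degree $d$ in $(B,Z)$. Define $-\kappa_d$ as the coefficient of $B^{d-1}Z$ in the source for $v$. If $\kappa_d=0$, solve by \eqref{Zid} and continue. At $d=\nu$ insert the logarithm and stop.
\end{proof}

In this recursion $g^{(d)}(0)$ first enters at order $d$, through $-g^{(d)}(0)\phi_1^d/d!$. Hence $\kappa_d$ is a nonconstant affine function of $g^{(d)}(0)$. The function $g+ih$ is an arbitrary complex combination of $p+1$ distinct exponentials, so its derivatives at $0$ of orders $0,\dots,p$ can be prescribed. We may thus prescribe $\kappa_1,\dots,\kappa_p$, as claimed in Remark~\ref{rem:ex}.

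For $0<\theta<1$ and $L=|\log\theta|$, the approximate solution obeys
\begin{equation}\label{scal}
\begin{aligned}
\phi^*(\sqrt\theta z,1-\theta)&=\phi^*(z,0),\\
\theta^{-1}v^*(\sqrt\theta z,1-\theta)&=v^*(z,0)-L\lambda^\nu z\cdot\Pc(B)z .
\end{aligned}
\end{equation}
So one rescaling moves $B$ by $-L\lambda^\nu\Pc(B)$. This drift produces the log correction.

\subsection{One rescaling step}
A \emph{state} is a quadruple $(\lambda,B,w,r)$ with $\lambda>0$, $w\in H^K$ and $\|r\|_{H^s}\le\lambda^P$. It represents the datum $w+r$ for \eqref{lam}. Its errors are
$$E_0=\|w-Q_B\|_\infty,\qquad E_K=\|\nabla^K(w-Q_B)\|_2,$$
$$E=\|(v,\phi)-(v^*,\phi^*)(\cdot,0)\|_{C^3(D)} .$$
Here $(v,\phi)$ are the variables of $w$, with $\phi$ near $0$. If $E_0$, $E_K$ and $\lambda$ are small, then $E\lesssim E_0+E_K+\lambda$.

\begin{proposition}\label{prop}
Let $\Kc$ be a compact set of positive definite matrices. There are $\theta,\delta\in(0,1)$ and $C_*$ with the following property. Consider a state with $B\in\Kc$ and $\lambda,E_0,E_K\le\delta$. Let $\lambda'$ satisfy $1\le\lambda/\lambda'\le1+L\lambda^\nu$, where $L=|\log\theta|$.

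Then the solution of \eqref{lam} with datum $w+r$ exists on $[0,1-\theta]$. It equals $w(t)+r(t)$, where
\begin{equation}\label{during}
\|w(t)-Q_B(\cdot,t)\|_X\le C_*(E_0+E_K+\lambda),\qquad\|r(t)\|_{H^s}\le C_*\lambda^P .
\end{equation}
Moreover, there are $\tau$, $z_*$ and a state $(\lambda',B',w',r')$ such that
$$w'+r'=\Rc\big[(w+r)(1-\theta)\big],\qquad\Rc f(z)=\tau^af(z_*+\zeta z),\qquad\zeta^2=\tau\lambda/\lambda',$$
and
\begin{gather}
|\tau-\theta|+|z_*|+\Big|B'-\frac\lambda{\lambda'}\big(B-L\lambda^\nu\Pc(B)\big)\Big|\le C_*E,\label{par}\\
E'\le\tfrac12E+C_*\lambda^{\nu+1},\label{Eloc}\\
E_0'\le\tfrac12E_0+C_*(E+\lambda),\qquad E_K'\le\tfrac12E_K+C_*(E_0+E+\lambda),\label{Eglob}\\
\|r'\|_{H^s}\le\tfrac12(\lambda')^P .\label{Er}
\end{gather}
If $r=0$, then $r(t)=0$ and $r'=0$.
\end{proposition}

\section{Stability of perturbation and blowup}
We first prove Proposition~\ref{prop}. Constants $C$ may depend on $n,F,s,K,\Kc$ but not on $\theta$, whereas $C_\theta$ may depend on $\theta$. We choose $\theta$ small in terms of the constants $C$, and then $\delta$ small in terms of $\theta$.

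Let $w(t)$ solve \eqref{lam} with datum $w$. Put $Q=Q_B(\cdot,t)$ and $\epsilon=w-Q$. Then
\begin{equation}\label{eps}
\epsilon_t=i\lambda\Delta\epsilon+i\lambda\Delta Q+F(Q+\epsilon)-F(Q).
\end{equation}
Since $|\nabla^dQ|\le C_{\theta,d}\langle z\rangle^{-2a-d}$, both $Q$ and $\Delta Q$ are bounded in $X$. To estimate $\|\epsilon\|_\infty$ we integrate \eqref{eps} pointwise, using $\|\Delta\epsilon\|_\infty\le C\|\epsilon\|_X$. To estimate $\|\nabla^K\epsilon\|_2$ we use the unitarity of $e^{i\lambda t\Delta}$. As long as $\|\epsilon\|_X\le1$, this gives
$$\|\epsilon(t)\|_X\le\|\epsilon(0)\|_X+C_\theta\int_0^t(\lambda+\|\epsilon\|_X).$$
By Gronwall's inequality, $w$ exists in $H^K$ on $[0,1-\theta]$ and satisfies \eqref{during}. The pointwise integration then also yields
\begin{equation}\label{sup}
\|\epsilon(t)\|_\infty\le C_\theta(E_0+\lambda).
\end{equation}
In the next two subsections we take $w'=\Rc w(1-\theta)$. The rough part is added in Section~\ref{sec:rough}.

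\subsection{Local stability analysis}
Call a term \emph{negligible} if its $C^3(D)$ norm is at most
$$C_\theta\big(E^2+\lambda E^{\frac\nu{\nu+1}}+\lambda^{\nu+1}\big).$$
This includes terms of size $C_\theta\lambda E$. By Young's inequality, a negligible term is at most $\frac14E+C_\theta\lambda^{\nu+1}$ when $\delta$ is small.

Let $e=(e_1,e_2)=(v,\phi)-(v^*,\phi^*)$ on $D$. By \eqref{during}, $\|e\|_{C^{2\nu+5}(D)}\le C_\theta\delta$. Interpolation on $D$ gives $\|e\|_{C^5}\le C\|e\|_{C^3}^{\nu/(\nu+1)}$. By \eqref{ray}, \eqref{polar} and Lemma~\ref{lem:app},
$$\partial_te_1=-g'(0)e_2+f_1,\qquad\partial_te_2=-\frac{am}ye_2+f_2,$$
$$\|f\|_{C^3}\le C_\theta\big(\|e\|_{C^3}^2+\lambda\|e\|_{C^3}^{\frac\nu{\nu+1}}+\lambda^{\nu+1}\big).$$
Young's and Gronwall's inequalities give
\begin{equation}\label{ebound}
\|e(t)\|_{C^3(D)}\le C_\theta(E+\lambda^{\nu+1}),
\end{equation}
so $f$ is negligible. Put $\beta=g'(0)/(1+am)$, $y_0=y|_{t=0}$ and $e_*=(e_1-\beta ye_2)|_{t=0}$. The quantity $e_1-\beta ye_2$ is conserved when $f=0$. Hence, up to negligible terms,
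\begin{equation}\label{esol}
e_2(t)=(y/y_0)^{am}e_2(0),\qquad e_1(t)=e_*+\beta ye_2(t).
\end{equation}

We now choose the parameters. Let $\pi$ be the Taylor polynomial of degree two of $e_*$ at $0$. Its coefficients are at most $CE$. Completing the square defines $\tau$, $z_*$ and $B_1$:
\begin{equation}\label{square}
\theta+z\cdot Bz+\pi(z)=\tau+(z-z_*)\cdot B_1(z-z_*).
\end{equation}
Set $B'=\frac\lambda{\lambda'}(B_1-L\lambda^\nu\Pc(B))$. Then \eqref{par} holds. Also $(\tau,\zeta,z_*,B',\lambda'/\lambda)$ differs from $(\theta,\sqrt\theta,0,B,1)$ by at most $C_\theta(E+\lambda^\nu)$. In particular we may assume $\theta/2\le\tau,\zeta^2\le2\theta$ and $|z_*|\le\sqrt\theta$, so that $z_*+\zeta D\subset D$.

The variables of $w'$ are
$$v'=\tau^{-1}v(z_*+\zeta z,1-\theta),\qquad\phi'=\phi(z_*+\zeta z,1-\theta).$$
They have four contributions that are not negligible.
\begin{enumerate}
\item The polynomial \eqref{square} contributes $1+\frac\lambda{\lambda'}z\cdot B_1z$ to $v'$.
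\item The correctors $v^*-y$ and $\phi^*$ are $O(\lambda)$. Changing their parameters by $C_\theta(E+\lambda^\nu)$, in the sense above, has a negligible effect. By \eqref{scal}, they combine with the first contribution to give $(v^*,\phi^*)(\cdot,0)$ for the parameters $(\lambda',B')$, up to negligible terms.
\item The remainder $e_*-\pi$ vanishes to second order at $0$, so $|\nabla^d(e_*-\pi)(z)|\le CE|z|^{3-d}$ for $d\le3$. Its contribution to $v'$ is at most $C\theta^{1/2}E$ in $C^3(D)$.
\item The terms of \eqref{esol} containing $e_2$ contribute at most $C\theta^{am}E$. Indeed, in the new variable, $y/\theta$ and $y_0$ are bounded in $C^3(D)$ and bounded below, uniformly in $\theta$.
\end{enumerate}
Thus $E'\le C(\theta^{1/2}+\theta^{am})E+\frac14E+C_\theta\lambda^{\nu+1}$. This gives \eqref{Eloc} for small $\theta$.

\subsection{Global and higher order stability analysis}
The function $\Rc Q_B(\cdot,1-\theta)-Q_{B'}$ vanishes when $(\tau,\zeta,z_*,B')=(\theta,\sqrt\theta,0,B)$. It is Lipschitz in these parameters with values in $X$. Hence
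\begin{equation}\label{diff}
\|w'-Q_{B'}-\Rc\epsilon(1-\theta)\|_X\le C_\theta(E+\lambda).
\end{equation}

On $D$, \eqref{ebound} gives $|\epsilon|\le C_\theta(E+\lambda)$. Outside $D$ we have $|Q|\le C$, with $C$ independent of $\theta$. There $|\epsilon_t|\le C|\epsilon|+C_\theta\lambda$, and so $|\epsilon|\le CE_0+C_\theta\lambda$. Together with \eqref{diff}, this yields
$$E_0'\le C\theta^aE_0+C_\theta(E+\lambda).$$

Next expand $\nabla^K(F(Q+\epsilon)-F(Q))$ by the Leibniz rule. The term $F'(Q)\nabla^K\epsilon$ has $L^2$ norm at most $\frac\Lambda{1-t}\|\nabla^K\epsilon\|_2$. Any other term has $q\ge1$ factors $\epsilon$ or $\bar\epsilon$, carrying $\alpha K$ derivatives in total, where $\alpha\le1$ and $\alpha<q$. By H\"older's inequality, \eqref{GN} and Young's inequality, its norm is at most
$$C_\theta\|\epsilon\|_\infty^{q-\alpha}\|\nabla^K\epsilon\|_2^\alpha\le\eta\|\nabla^K\epsilon\|_2+C_{\theta,\eta}\|\epsilon\|_\infty$$
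for any $\eta>0$. Here we used $\|\epsilon\|_X\le1$. With \eqref{sup} we obtain
$$\|\nabla^K\epsilon(t)\|_2\le E_K+C_\theta(E_0+\lambda)+\int_0^t\Big(\frac\Lambda{1-t'}+1\Big)\|\nabla^K\epsilon(t')\|_2\,dt' .$$
Therefore $\|\nabla^K\epsilon(1-\theta)\|_2\le3\theta^{-\Lambda}E_K+C_\theta(E_0+\lambda)$. The map $\Rc$ multiplies this seminorm by $\tau^a\zeta^{K-n/2}\le C\theta^{\Lambda+1}$, by the choice of $K$. So
$$E_K'\le C\theta E_K+C_\theta(E_0+E+\lambda),$$
and \eqref{Eglob} follows for small $\theta$.

\subsection{Rough perturbations}\label{sec:rough}
The rough part solves $r_t=i\lambda\Delta r+F(w+r)-F(w)$. We use the Strichartz norm $S$ of Appendix~\ref{app}. Since $w$ is bounded in $X$, estimates \eqref{str} and \eqref{multi} give
$$\|r\|_{S[0,t]}\le C\lambda^P+C_\theta\int_0^t\|r\|_{H^s}+C_\theta\lambda^{-1}\|r\|_{S[0,t]}^2$$
as long as $\|r\|_S\le1$. By Gronwall's inequality and continuity, $r$ exists on $[0,1-\theta]$ and $\|r\|_S\le C_\theta\lambda^P$.

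At high frequency the factor $C_\theta$ can be removed. Let $N=\lambda^{-2}$, and let $\Pi$ be the Fourier projection onto $|\xi|>N$. Split the source in the equation for $r$ into three parts.
\begin{enumerate}
\item For $F'(Q)r=\frac ayF'(1)r$ we use the smoothing estimate \eqref{smooth}. It applies because $\langle z\rangle/y$ is bounded with all its derivatives.
\item For $(F'(w)-F'(Q))r$ we use $\|\epsilon\|_X\le C_\theta\delta$.
\item For the terms of degree at least two in $r$ we use \eqref{multi}.
\end{enumerate}
Duhamel's formula gives
$$\|\Pi r(1-\theta)\|_{H^s}\le\lambda^P+C_\theta\lambda^P\big((\lambda N)^{-1/2}+\delta+\lambda^{P-1}\big)\le2\lambda^P .$$
Define $r'=\Rc\Pi r(1-\theta)$. Since $\zeta N\ge1$,
$$\|r'\|_{H^s}\le C\tau^a\zeta^{s-n/2}\lambda^P\le C\theta^{(s-s_c)/2}\lambda^P .$$
As $s>s_c$, this proves \eqref{Er} for small $\theta$.

Finally we add $\Rc(1-\Pi)r(1-\theta)$ to $w'$. Its $H^K$ norm is at most $C_\theta N^K\lambda^P=C_\theta\lambda^{\nu+2}$, so \eqref{Eloc} and \eqref{Eglob} persist. Proposition~\ref{prop} is proved. \qed

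\subsection{Finite time blowup}
Assume $\kappa>0$, and define
$$\Gc(B)=\frac1\nu\Big(\tr\big(B^{-1}\Pc(B)\big)-\log\det B\Big).$$
If $\nu\ne2$, the trace equals $\kappa\tr B^\nu$. If $\nu=2$, it equals $\frac\kappa n(\tr B)^2+c_2|B^\circ|^2$, where $B^\circ$ is the trace-free part of $B$. In every case $\Gc$ is strictly convex and has compact sublevel sets in the positive cone. Moreover
\begin{equation}\label{grad}
B\,\nabla\Gc(B)\,B=\Pc(B)-B/\nu ,
\end{equation}
so its only critical point is $bI$.

\begin{lemma}\label{lem:iter}
For each $B_0$ there is $\delta(B_0)>0$ with the following property. Suppose that a solution of \eqref{nls} satisfies, for some $t_0,x_0,\tau_0,\ell_0$,
\begin{equation}\label{entry}
\begin{gathered}
\tau_0^au(x_0+\ell_0z,t_0)=w_0+r_0,\qquad\lambda_0:=\tau_0/\ell_0^2<\delta(B_0),\\
w_0\in H^K,\qquad\|w_0-Q_{B_0}\|_X<\delta(B_0),\qquad\|r_0\|_{H^s}<\lambda_0^P .
\end{gathered}
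\end{equation}
Then \eqref{profile} holds in $X+H^s$, with $0<T-t_0\le2\tau_0$ and $|x_*-x_0|\le\ell_0$. If $r_0=0$, it holds in $X$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop} repeatedly, with $\Kc=\{\Gc\le\Gc(B_0)+1\}$ and
$$\lambda_d^{-\nu}=\lambda_0^{-\nu}+dL,\qquad d=0,1,2,\dots$$
Then $\sum\lambda_d^\nu=\infty$ and $\sum\lambda_d^{\nu+1}\lesssim\lambda_0$. Write $E^{(d)}$ for the local error at step $d$. The recursions \eqref{Eloc} and \eqref{Eglob} are triangular. So, as long as the iteration runs, all three errors and the sum $\sum_dE^{(d)}$ are $O(\delta(B_0))$. By \eqref{par} and \eqref{grad},
$$B_{d+1}=B_d-L\lambda_d^\nu B_d\nabla\Gc(B_d)B_d+O(E^{(d)}+\lambda_d^{\nu+1}).$$
Hence, for some $c>0$,
$$\Gc(B_{d+1})\le\Gc(B_d)-c\lambda_d^\nu|\nabla\Gc(B_d)|^2+O(E^{(d)}+\lambda_d^{\nu+1}).$$
For small $\delta(B_0)$ the matrices stay in $\Kc$, the iteration never stops, and the errors tend to zero. The last inequality shows that $\Gc(B_d)$ converges and that $\liminf|\nabla\Gc(B_d)|=0$. Therefore $B_d\to bI$.

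In the original variables, step $d$ reads
$$\tau_d^au(x_d+\ell_dz,t_d+\tau_dt')=w_d(t')+r_d(t'),\qquad0\le t'\le1-\theta,$$
where $\ell_d^2=\tau_d/\lambda_d$ and
$$t_{d+1}=t_d+(1-\theta)\tau_d,\quad\frac{\tau_{d+1}}{\tau_d}=\theta+O(E^{(d)}),\quad|x_{d+1}-x_d|\lesssim E^{(d)}\ell_d .$$
Summing geometric series, we find $t_d\to T$ and $x_d\to x_*$ with the stated bounds. We also find $T-t_d=\tau_d(1+o(1))$ and $|x_*-x_d|=o(\ell_d)$. Since the $E^{(d)}$ are summable, $|\log\tau_d|=dL+O(1)\sim\lambda_d^{-\nu}$. So for $t=t_d+\tau_dt'$,
$$T-t\sim(1-t')\tau_d,\qquad\ell(t)\sim\sqrt{1-t'}\,\ell_d .$$
The claim now follows from \eqref{during} and the identity $(1-t')^aQ_B(\sqrt{1-t'}z,t')=Q_B(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}, except for the last sentence]
Let $\Oc_s$ be the set of data whose $H^s$ solution satisfies \eqref{entry} at some time, for some choice of the parameters. It is nonempty, since smooth truncations of $Q_{B_0}$ approximate it in $X$. It is open, since the flow is continuous in $H^s$ and a small change of $u(t_0)$ can be put into $r_0$.

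Lemma~\ref{lem:iter} gives \eqref{profile}. Take an admissible $s'\le s$ with $s'<n/2$, and put $q=2n/(n-2s')$. By \eqref{profile},
$$\|u(t)\|_{H^s}\gtrsim\|u(t)\|_q\gtrsim(T-t)^{-a}\ell(t)^{n/q}\to\infty .$$
For large $d$, the state at time $t_d$ satisfies \eqref{entry} with $B_0=bI$. Solutions with nearby data satisfy it with the same parameters. Their blowup times and points are thus within $2\tau_d$ of $t_d$ and within $\ell_d$ of $x_d$. This proves the continuity of $T$ and $x_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If $\kappa>0$, use Lemma~\ref{lem:iter} with $r_0=0$. Suppose that $\kappa<0$ and that such a solution exists, and put $\lambda(t)=(T-t)/l(t)^2$. Take $t_0$ near $T$. Below, $o(1)$ refers to $t_0\to T$.

Let $\Kc$ be a compact neighborhood of $\{\mu B:\frac13\le\mu\le3\}$. Iterate Proposition~\ref{prop} from time $t_0$, with $r=0$ and with $\lambda=\lambda(t_0)$ held fixed. As long as $B_d\in\Kc$, the errors are $o(1)$, the times $t_d$ are less than $T$, and the first $d$ local errors sum to $o(1)+O(d\lambda^{\nu+1})$. Since $\tr(B^{-2}\Pc(B))=\kappa\tr B^{\nu-1}<0$ for every positive definite $B$, \eqref{par} gives
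\begin{equation}\label{down}
\tr B_d^{-1}\le\tr B^{-1}+o(1)-cd\lambda^\nu .
\end{equation}
We have two rescaled descriptions of $u(t_d)$, one from the iteration and one from the hypothesis. In each of them, a maximum point of $|u(t_d)|$ lies at $z=o(1)$. Computing the Hessian of $a|u(t_d)|^{1-p}$ at that point in both ways gives
$$\lambda(t_0)(B_d+o(1))=\lambda(t_d)(B+o(1)).$$
So $B_d$ stays within $o(1)$ of a multiple of $B$. It moves by $o(1)$ at each step. By \eqref{down}, it therefore remains in $\Kc$ until $\tr B_d^{-1}\le\frac12\tr B^{-1}$, and this occurs after finitely many steps. At that step $\lambda(t_d)\ge\frac32\lambda(t_0)$. As this holds for every $t_0$ near $T$, it contradicts $\lambda(t)\to0$.
\end{proof}

\section{Final profile and large data}
\subsection{Single point blowup}
We prove the last sentence of Theorem~\ref{thm1}. The solution remains Schwartz for $t<T$. Let $\eta=|\log(T-t)|$, taken large, and let $U(z,\eta)$ be the rescaled solution in \eqref{profile}. Then
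\begin{equation}\label{U}
U_\eta+c\,z\cdot\nabla U+aU=i\eta^{-1/\nu}\Delta U+F(U),\qquad c=\frac12-\frac1{2\nu\eta}.
\end{equation}
Put $K_0=n+24$. By Lemma~\ref{lem:iter}, $U$ is bounded in $L^\infty\cap\dot H^{K_0}$. Also $\sup_{|z|\ge R}|U|$ is as small as we like when $R$ and $\eta$ are large.

Let $J$ be the largest integer with $K_0-2J>n/2$, and define
$$Y_d=\|\langle z\rangle^d\nabla^{K_0-d}U\|_2,\qquad0\le d\le J .$$
We claim that every $Y_d$ is bounded. This is known for $d=0$. For $d\ge1$, integration by parts in \eqref{U} gives
$$\partial_\eta Y_d\le-\big(a+c(K_0-2d-\tfrac n2)\big)Y_d+CY_{d-1}+\|\langle z\rangle^d\nabla^{K_0-d}F(U)\|_2 .$$
In the last norm, the part from $|z|\le R$ is bounded. On $A_\rho=\{\rho<|z|<2\rho\}$ we use the rescaled Moser inequality
$$\|\nabla^qF(U)\|_{L^2(A_\rho)}\lesssim\|U\|_{L^\infty(A_\rho)}^{p-1}\big(\|\nabla^qU\|_{L^2(A_\rho)}+\rho^{\frac n2-q}\|U\|_{L^\infty(A_\rho)}\big).$$
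We take $q=K_0-d$ and sum over dyadic $\rho\ge R$. The sum converges since $K_0-2d>n/2$. For large $R$ we obtain $\partial_\eta Y_d\le-\frac a2Y_d+C(Y_{d-1}+1)$. The claim follows by induction.

Now take $q=K_0-J$. Since $K_0-2J-n/2\le2$, we have $\rho^{q-n/2}\|\nabla^qU\|_{L^2(A_\rho)}\lesssim\rho^2$. Interpolation on $A_\rho$ gives, for $\rho\ge1$,
\begin{equation}\label{lap}
\|\Delta U\|_{L^\infty(A_\rho)}\lesssim\rho^{-2+2\vartheta}\|U\|_{L^\infty(A_\rho)}^{1-\vartheta},\qquad\vartheta=\frac2{q-n/2}\le\frac16 .
\end{equation}
Recall that $a\le1$. Along the curves $z_\eta=cz$ in $|z|\ge R$, \eqref{U} and \eqref{lap} give
$$\frac d{d\eta}\big(|z|^a|U|\big)\le-\frac a4|z|^a|U|+C .$$
So $|U|\lesssim\langle z\rangle^{-a}$. Inserting this in \eqref{lap}, we find
\begin{equation}\label{decay}
|\Delta U|\lesssim\langle z\rangle^{-2a-1/2}.
\end{equation}
Outside a fixed neighborhood of $x_*$, these bounds say that $|u|^{p-1}\lesssim\ell/(T-t)$ and $|\Delta u|\lesssim(T-t)^{-a}\ell^{2a-3/2}$. Both are integrable in time. By \eqref{nls} and Gronwall's inequality, $u$ is bounded there and converges uniformly.

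For $x$ near $x_*$, let $t_x$ satisfy $\ell(t_x)=|x-x_*|$. Put $\tau_x=T-t_x$ and $\eta_x=|\log\tau_x|$. The function $f(t')=\tau_x^au(x,t_x+\tau_xt')$ solves $f_{t'}=F(f)+e$ on $[0,1)$. By \eqref{decay},
$$\int_0^1|e|\,dt'\lesssim\eta_x^{-1/\nu}\int_0^\infty\exp\Big(a\sigma-(2a+\tfrac12)c(\eta_x)\sigma\Big)d\sigma\to0\quad\text{as }x\to x_* .$$
By \eqref{profile}, $f(0)\to(a/(1+b))^a$. Continuous dependence for the ODE gives $f(1)\to(a/b)^a$. Finally, $|x-x_*|^2=\tau_x\eta_x^{1/\nu}$ and $\eta_x\sim2\big|\log|x-x_*|\big|$. This is \eqref{final}. \qed

\subsection{Generic large data}
We prove Theorem~\ref{thm3}(i). For a Schwartz function $\varphi$, let $V$ solve $V_t=F(V)$ with $V(0)=\varphi$, and let $W(x)\in(0,\infty]$ be the lifespan of $V(x,\cdot)$. The function $W$ is lower semicontinuous and tends to infinity with $|x|$. It is finite unless $\varphi(x)$ lies on one of the closed rays $\cos m\phi=-1$. When it is finite, $V(x,\cdot)$ blows up along one of the rays $e^{im\phi}=1$. These rays are equivalent by symmetry, so we describe the ray $\phi=0$.

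Let $\psi$ be the analytic solution near $0$ of $h\psi'=-mg\psi$ with $\psi(0)=0$ and $\psi'(0)=1$. Then $I=R^m\psi(\phi)$ is constant along the ODE, and the remaining lifespan is
$$\int_R^\infty\frac{d\rho}{\rho^p\,g(\psi^{-1}(I\rho^{-m}))} .$$
This equals $aR^{1-p}$ times an analytic function of $IR^{-m}$ with value $1$ at $0$. We invert this relation. If $V(x_0,\cdot)$ blows up along the ray, then near $(x_0,W(x_0))$,
\begin{equation}\label{odeform}
V=(a/\tilde y)^a\,\Theta\big(I(x)\tilde y^{am}\big),\qquad\tilde y=W(x)-t>0 .
\end{equation}
Here $W$ and $I$ are smooth, $\Theta$ is analytic and $\Theta(0)=1$.

Consider the set of $\varphi$ for which $W$ has a finite minimum, attained at a single point $x_0$, with $\nabla^2W(x_0)>0$. It is open, because the lifespan of the ODE is lower semicontinuous in the initial value and smooth where finite. To see that it is dense, first perturb $\varphi$ so that $W$ is finite somewhere, and let $x_0$ be a minimum point. Then multiply $\varphi$ by $1+\varepsilon e^{-|x-x_0|^2}$. This multiplies $W$ by $(1+\varepsilon e^{-|x-x_0|^2})^{1-p}$, which makes the minimum unique and nondegenerate.

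Take $\varphi$ in this set, and multiply it by $\omega$ so that \eqref{odeform} applies. Put $T_0=W(x_0)$ and $B_0=\frac12\nabla^2W(x_0)$. Near $x_0$ we have $\tilde y\simeq T_0-t+|x-x_0|^2$, and \eqref{odeform} gives $|\nabla^dV|\lesssim\tilde y^{-a-d/2}$. Away from $x_0$, $V$ is bounded in $H^K$ up to time $T_0$. By Taylor expansion and dominated convergence,
$$\tau^aV(x_0+\sqrt\tau z,T_0-\tau)\to Q_{B_0}\quad\text{in }X\text{ as }\tau\to0 .$$
Fix $\tau$ so that the distance is less than $\delta(B_0)$.

The solution with datum $M\varphi$ is $Mw(x,M^{p-1}t)$, where $w$ solves \eqref{lam} with $\lambda=M^{1-p}$ and datum $\varphi$. The function $V$ solves the same equation with the error $-i\lambda\Delta V$. So Duhamel's formula and Gronwall's inequality give $\|w-V\|_{H^K}=O(\lambda)$ on $[0,T_0-\tau]$. For large $M$, condition \eqref{entry} therefore holds with $\lambda_0=\lambda$ and $r_0=0$. \qed

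\subsection{Density of blowup}\label{sec:dense}
We prove Theorem~\ref{thm3}(ii). Here $s_c<0$, and we take $s=0$. Let $u^1$ be a global $L^2$ solution. Let $u^2$ be a solution from Lemma~\ref{lem:iter} with $r_0=0$, blowing up at time $T$. By scaling we may take $\|u^2(0)\|_2$ as small as we like.

Rescale both solutions as in \eqref{profile}. The rescaled $u^2(t)$ tends to $Q_{bI}$ in $X$. The rescaled $u^1(t)$, and each of its translates, has $L^2$ norm $O((T-t)^{-s_c/2})$. This is much smaller than $|\log(T-t)|^{-P/\nu}$. So for some $t_0<T$ the sums $u^1+u^2(\cdot-x_1)$ satisfy \eqref{entry} at time $t_0$, with a margin independent of $x_1$.

These sums solve \eqref{nls} up to an error bounded by
$$C\,|u^1|\,|u^2(\cdot-x_1)|\,\big(|u^1|+|u^2(\cdot-x_1)|\big)^{p-2}.$$
As $|x_1|\to\infty$, the error tends to zero in the dual Strichartz space $L^{\gamma_p'}([0,t_0];L^{\rho_p'})$. By the perturbation statement in Appendix~\ref{app}, $u^1(0)+u^2(\cdot-x_1,0)\in\Oc_0$ for large $|x_1|$. Thus every datum with a global solution lies on the boundary of the open set $\Oc_0$. That boundary is nowhere dense. \qed

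\medskip
Finally we verify Remark~\ref{rem:sharp}. Let $\varphi\in C_c^\infty$ satisfy \eqref{entry} at time $0$ with $r_0=0$, and let $u_0$ be Schwartz. Since $\varepsilon^{2a}u_0(\varepsilon\,\cdot)\to0$ in $X$, Lemma~\ref{lem:iter} shows that the solution with datum $u_0+\varepsilon^{-2a}\varphi(\cdot/\varepsilon)$ blows up in time $O(\varepsilon^2)$. For $0\le s<s_c$, the perturbation has $H^s$ norm $O(\varepsilon^{s_c-s})$.

\appendix
\section{Local well-posedness}\label{app}
We record the standard estimates used above, with their dependence on $\lambda\in(0,1]$. Fix an admissible $s'\le s$ with $s'<n/2$. For $2\le q\le p$ put, as in \cite{CW},
$$\rho_q=\frac{n(q+1)}{n+s'(q-1)},\qquad\frac2{\gamma_q}=\frac n2-\frac n{\rho_q}.$$
Then $(q+1)/\gamma_q=(q-1)(n-2s')/4<1$, so $(\gamma_q,\rho_q)$ is a non-endpoint Strichartz pair. On a time interval of length at most one, define
$$\|r\|_S=\|r\|_{L^\infty H^s}+\sum_{q=2}^p\lambda^{1/\gamma_q}\|r\|_{L^{\gamma_q}W^{s,\rho_q}},\qquad\mathcal If=\int_0^te^{i\lambda(t-t')\Delta}f(t')\,dt' ,$$
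where $W^{s,\rho}$ is the Bessel potential space. The fractional Leibniz rule and the Sobolev embedding of $W^{s',\rho_q}$ give
$$\|r_1\cdots r_q\|_{W^{s,\rho_q'}}\lesssim\prod_d\|r_d\|_{W^{s,\rho_q}} .$$
After the change of time $t\mapsto\lambda t$, the Strichartz estimates \cite{Caz} and H\"older's inequality yield
\begin{gather}
\|e^{i\lambda t\Delta}r_0+\mathcal If\|_S\lesssim\|r_0\|_{H^s}+\|f\|_{L^1H^s},\label{str}\\
\|\mathcal I(\chi\,r_1\cdots r_q)\|_S\lesssim\lambda^{-1}\|\chi\|_{L^\infty_tC_b^{\lceil s\rceil}}\prod_d\|r_d\|_S .\label{multi}
\end{gather}
Any factor may be replaced by its conjugate. The usual contraction argument gives existence, uniqueness in $S$, continuous dependence in $H^s$, and persistence of smoothness and decay \cite{CW,Caz}. Applied on finitely many short intervals, it also gives the perturbation statement: an approximate solution, bounded in $S$ and with small error in a dual Strichartz norm, stays close to the exact solution with the same datum.

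The smoothing estimate is
\begin{equation}\label{smooth}
\|\Pi\,\mathcal If\|_{L^\infty H^s}\lesssim(\lambda N)^{-1/2}\|\langle z\rangle f\|_{L^2H^s},
\end{equation}
where $\Pi$ projects onto $|\xi|>N$. We recall the argument of \cite{KPV}. If $\hat r_0$ is supported in $\pm\xi_1\ge N/\sqrt n$, the substitution $\xi_1\mapsto\lambda\xi_1^2$ and Plancherel's theorem give
$$\sup_{z_1}\|e^{i\lambda t\Delta}r_0\|_{L^2(dt\,dz_2\cdots dz_n)}\lesssim(\lambda N)^{-1/2}\|r_0\|_2 .$$
Split $\{|\xi|>N\}$ into $2n$ such pieces, one for each coordinate and sign. Since $\langle z_1\rangle^{-1}\in L^2(\Rb)$,
$$\|\langle z\rangle^{-1}e^{i\lambda t\Delta}\Pi r_0\|_{L^2_{t,z}}\lesssim(\lambda N)^{-1/2}\|r_0\|_2 .$$
The dual inequality is \eqref{smooth} for $s=0$. For general $s$, apply it to $\langle\nabla\rangle^sf$ and use $\|\langle z\rangle\langle\nabla\rangle^sf\|_2\lesssim\|\langle z\rangle f\|_{H^s}$.

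\end{document}
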